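\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.05in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}
\newtheorem{rem}{Remark}
\newtheorem{prob}{Problem}
\newenvironment{proof}[1][Proof]{\par\noindent{\bf #1. }}{\hfill$\Box$\par\medskip}

\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E\,}
\newcommand{\Ent}{\mathsf H}
\newcommand{\Inf}{\mathsf I}
\newcommand{\Kb}{\overline K}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Ir}{Ir}

\title{Zero-error source--channel rates of graphs\\ are uncomputable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A source word is encoded for a free noisy channel. A second message, sent over
an expensive noiseless channel, must protect the receiver from every harmful
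misreading. The optimal rate $R(G,H)$ of the second message depends on two
graphs and extends the Dilworth rate of vertex-transitive digraphs. We prove
that no algorithm can tell $R(G,H)=0$ from $R(G,H)\ge1$, even for undirected
vertex-transitive graphs. It follows that the graph information ratio and the
asymptotic spectrum distance cannot be computed to within any additive
constant, and that no computable list of bounds can replace the asymptotic
spectrum of graphs. The proof forces every good zero-error code to act
approximately as a permutation of coordinates, and then applies the
undecidability of subgroup tests due to Bowen, Chapman, Lubotzky and Vidick.
\end{abstract}

\section{Introduction}

Suppose that Alice dictates a long order to Bob, who runs a warehouse. The call
is free, but the line is poor and certain sounds may be heard as certain
others. Some mix-ups do no damage, since one brand of screws may well replace
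another. Other mix-ups must never go unnoticed. After the call Alice therefore
sends a written note, which is sure to arrive intact but is paid for by the
character. The two of them know which sounds can be confused and which
replacements are harmless, and they may agree in advance on any code for the
call and for the note. How short can the note be?

If the first message is sent uncoded and every mistake is harmful, the answer
is the Dilworth rate of Simonyi and T\'oth \cite{ST}, a directed version of
Witsenhausen's rate \cite{Wits}. They ask for its value on specific digraphs,
and point out that the same task is notoriously hard for the Shannon capacity
\cite{Sha} and the Sperner capacity. Behind all these problems lies the
question whether the asymptotic behaviour of AND powers of finite graphs can be
determined by any method at all.

We show that for the problem of Alice and Bob it cannot. Given the two graphs
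that describe the situation, no algorithm can approximate the optimal rate,
however large an additive error it is allowed. The same holds for the number
of source letters that can be sent per channel use when there is no note. This
is the graph information ratio \cite{WS}, the zero-error counterpart of the
ratio in Shannon's source--channel theorem. Our proof needs both graphs to be
non-trivial. It does not decide whether the Shannon capacity or the Dilworth
rate of a single graph is computable.

\medskip
In Section~\ref{sec:rate} we define the rate, relate it to known parameters,
and state the main theorem. Section~\ref{sec:codes} introduces a problem about
permuting the coordinates of linear codes and derives its undecidability from
the work \cite{BCLV,BCV} on the Aldous--Lyons conjecture.
Section~\ref{sec:graphs}, the main part of the paper, turns every instance of
that problem into a pair of graphs. In Section~\ref{sec:cons} we finish the
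proof and draw its consequences. Section~\ref{sec:open} lists some questions
that remain.

Logarithms and entropies are binary, and graphs are finite, loopless and have
at least one vertex. We write $[n]=\{1,\dots,n\}$.

\section{The relative Dilworth rate}\label{sec:rate}

\subsection{The communication model}

The noisy channel is described by a digraph $H$, whose edge $(x,x')$ says that
the letter $x$ may be received as $x'$. The source is described by a digraph
$G$, whose edge $(z,z')$ says that taking $z$ for $z'$ is harmless. As in
\cite{ST}, an undirected graph is regarded as a symmetrically directed one. In
the AND product $G\wedge G'$ a pair sends an edge to a different pair if, in
each coordinate, the entries are equal or form an edge. The $n$-th AND power
$G^{\wedge n}$ thus describes words of length $n$. We denote the edgeless graph
on $M$ vertices by $\Kb_M$.

Alice encodes a source word $z$ as a channel word $\psi(z)$ and a note $c(z)$.
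Bob looks for a word $\tilde z$ whose two encodings agree with what he has
received. If there is none, he has detected an error. Otherwise he acts on any
such $\tilde z$, and this has to be harmless in every coordinate.

\begin{defi}
We write $G\le H$ if there is a map $V(G)\to V(H)$ that takes every ordered
pair of distinct vertices which is not an edge to a pair of the same kind.

A {\em scheme} of length $n$ with $M$ messages for $(G,H)$ is a pair of maps
$\psi:V(G)^n\to V(H)^n$ and $c:V(G)^n\to[M]$ which together witness
$$G^{\wedge n}\le H^{\wedge n}\wedge\Kb_M.$$
Let $M_n(G,H)$ be the least possible $M$. The {\em relative Dilworth rate} is
$$R(G,H)=\lim_{n\to\infty}\frac1n\log M_n(G,H)=\inf_n\frac1n\log M_n(G,H).$$
\end{defi}

The limit exists and equals the infimum because schemes can be concatenated.
Directly from the definition,
\begin{equation}\label{eq:scale}
R(G^{\wedge j},H^{\wedge j})=jR(G,H),\qquad
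R(G,H\wedge\Kb_M)\ge R(G,H)-\log M.
\end{equation}

\begin{rem}
{\rm The name has the following reason. If $G=\Kb_q$, a scheme exists exactly
when $M\alpha(H^{\wedge n})\ge q^n$, where $\alpha$ is the independence number.
For $q=|V(H)|$ we get $R(\Kb_q,H)=\log q-\Gamma(H)$. Here
$\Gamma(H)=\lim\frac1n\log\alpha(H^{\wedge n})$ is the Sperner capacity of the
complement of $H$, and it is the logarithmic Shannon capacity of $H$ in the
undirected case. For vertex-transitive $H$, Simonyi and T\'oth \cite{ST} prove
that $\log q-\Gamma(H)$ is the Dilworth rate of $H$.} $\Diamond$
\end{rem}

\subsection{Information ratio and the asymptotic spectrum}

From now on all graphs are undirected, which only makes our negative results
stronger. Powers of two graphs were compared by K\"orner and Marton \cite{KM},
who used induced embeddings. The relation $\le$ between powers was studied by
Fritz \cite{Fr} and by Wang and Shayevitz \cite{WS}. The latter authors define
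the {\em information ratio}
$$\Ir(H/G)=\sup\{k/n:\ G^{\wedge k}\le H^{\wedge n}\}.$$

A {\em spectral point} is a real graph parameter $F$ that is monotone under
$\le$, multiplicative under the AND product, additive under disjoint union, and
equal to $1$ on a single vertex. These properties give $1\le F(G)\le|V(G)|$.
The set of spectral points is the {\em asymptotic spectrum} of graphs. It
contains the Lov\'asz number \cite{Lov} and the fractional clique cover number,
as well as continuous families of further points \cite{Vr,MD}. Zuiddam's
duality theorem \cite{Zui} states, in our notation, that $R(G,H)=0$ if and only
if $F(G)\le F(H)$ for every spectral point $F$. De Boer, Buys and Zuiddam
\cite{BBZ} study the {\em asymptotic spectrum distance} $\sup_F|F(G)-F(H)|$.

\begin{prop}\label{prop:dual}
$\displaystyle R(G,H)=\max\Bigl\{0,\ \sup_F\log\frac{F(G)}{F(H)}\Bigr\}$,
where $F$ runs over the spectral points.
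\end{prop}

\begin{proof}
A scheme gives $F(G)^n\le M F(H)^n$, so the left side is at least the right
side. If a rational number $i/j$ exceeds the right side, the duality theorem
gives $R(G^{\wedge j},H^{\wedge j}\wedge\Kb_{2^i})=0$. Then $R(G,H)\le i/j$ by
(\ref{eq:scale}).
\end{proof}

\subsection{The main result}

\begin{thm}\label{thm:main}
There is an algorithm which, given a Turing machine $\cal M$, produces two
undirected vertex-transitive graphs $G$ and $H$ with the following properties.
\begin{enumerate}
\item[(i)] If $\cal M$ halts, then $G^{\wedge n}\le H^{\wedge n}$ for some
$n\ge1$. In particular, $R(G,H)=0$.
\item[(ii)] If $\cal M$ does not halt, then $R(G,H)\ge1$.
\end{enumerate}
\end{thm}

\begin{rem}
{\rm The computability of zero-error rates has been approached from several
sides. Alon and Lubetzky \cite{AL1} showed that a fixed number of terms of the
sequence $\alpha(H^{\wedge n})$ cannot approximate the Shannon capacity. Boche
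and Deppe \cite{BD} proved that zero-error capacity is not a computable
function of the real transition probabilities of a channel. This leaves open
the case where the input is a finite graph. Li \cite{Li} proved that the exact
solvability of coding networks is undecidable, and Bhattacharyya, Mehta and
Zhao \cite{BMZ} proved that a one-shot zero-error capacity assisted by
entanglement is uncomputable. Theorem~\ref{thm:main} concerns an asymptotic
rate for one classical sender and one receiver, with finite graphs as the
input, and it rules out approximation.} $\Diamond$
\end{rem}

\section{Rearranging linear codes}\label{sec:codes}

\subsection{Subgroup tests}

A {\em test} consists of a finite set $S$ of generators, a finite set $\cal K$
of words in the free group on $S$, and a family $\cal A$ of subsets of
$\cal K$. A {\em finite action} $\sigma$ assigns to each generator a
permutation of a finite non-empty set $X$. It extends to words by
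$\sigma(ww')=\sigma(w)\circ\sigma(w')$. A point $x\in X$ {\em passes} the test
if $\{w\in{\cal K}:\sigma(w)x=x\}\in\cal A$, and {\em fails} otherwise.

\begin{thm}[Bowen, Chapman, Lubotzky and Vidick \cite{BCLV,BCV}]\label{thm:AL}
There is an algorithm which, given a Turing machine $\cal M$, produces a test
and a rational number $\lambda>0$ such that the following holds. If $\cal M$
halts, there is a finite action in which every point passes. If $\cal M$ does
not halt, then in every finite action at least $\lambda|X|$ points fail.
\end{thm}

This combines the second main result of \cite{BCLV}, which converts tailored
games into subgroup tests with an explicit loss in soundness, with
\cite[Theorem~7.4]{BCLV}. The latter is proved in \cite{BCV} and strengthens
$\mathrm{MIP}^*=\mathrm{RE}$ \cite{MIP}. A subgroup test in \cite{BCLV} is a
probability distribution on finitely many tests in our sense. The form above
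follows by taking the conjunction of those that have positive probability.

\subsection{The defect of a pair of codes}

\begin{defi}
A {\em colored pair of codes} consists of a finite non-empty set $P$ of
positions, a coloring of $P$, an alphabet $\Sigma=\F_2^b$ with $b\ge1$, and two
$\F_2$-linear subspaces $C,D\subseteq\Sigma^P$.

We regard $C^n$ and $D^n$ as subspaces of $\Sigma^{P\times[n]}$, and give
$(j,i)\in P\times[n]$ the color of $j$. A {\em rearrangement of length $n$} is
a color-preserving permutation $\pi$ of $P\times[n]$. Put
$$E_\pi=\{u\in C^n:\ u\circ\pi\in D^n\},\qquad \df(\pi)=\dim C^n-\dim E_\pi.$$
The {\em defect} $\Delta(C,D)$ is the infimum of $\df(\pi)/n$ over all $n$ and
all rearrangements $\pi$ of length $n$.
\end{defi}

\begin{prop}\label{prop:codes}
There is an algorithm which, given a Turing machine $\cal M$, produces a
colored pair of codes, an integer $\rho\ge0$ and a rational $\lambda>0$ such
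that the following holds. If $\cal M$ halts, then for some $n$ there is a
rearrangement $\pi$ of length $n$ with $\df(\pi)=\rho n$. If $\cal M$ does not
halt, then $\Delta(C,D)\ge\rho+\lambda$.
\end{prop}

\begin{proof}
Take the test and the number $\lambda$ of Theorem~\ref{thm:AL}.

\smallskip\noindent
{\em Step 1: removing the conditions $\sigma(w)x\ne x$.}
As in \cite{BCLV}, we use an involution as a sign. Let $S'$ be obtained from
$S$ by adding generators $g_i$ for $i\in I=[2|{\cal K}|+1]$, and let $J$ be one
more letter. Call an action of $S'\cup\{J\}$ {\em admissible} if $\sigma(J)$ is
an involution without fixed points. For each $A\in\cal A$ and each map
$i:{\cal K}\setminus A\to I$ form the set of words
$$A\ \cup\ \{\,g_{i(w)},\ w^{-1}Jg_{i(w)}w:\ w\in{\cal K}\setminus A\,\}.$$
These sets will be called {\em clauses}. To have at least one clause we also
include $\{J\}$. Let $\cal T$ be the set of clauses. A point {\em satisfies} a
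clause if it is fixed by all its words.

In an admissible action, a point $x$ that satisfies a clause passes the test.
Indeed, the clause is not $\{J\}$, so it comes from some $A\in\cal A$, and the
words of $A$ fix $x$. If a word $w\in{\cal K}\setminus A$ also fixed $x$, then
the two words associated with $w$ would give $\sigma(J)x=x$.

Conversely, suppose that every point passes in an action of $S$ on $[n]$. Join
$x$ to $\sigma(w)x$ whenever $w\in\cal K$ and these points differ. The
resulting graph has maximum degree at most $2|{\cal K}|$, so we can label its
vertices by elements of $I$, with different labels on adjacent vertices. Let
$S$ act on the second coordinate of $\F_2\times[n]$, and let $J$ flip the first
coordinate. Let $g_i$ fix $(e,x)$ if $x$ has label $i$, and flip $e$ otherwise.
This action is admissible and every point $(e,x)$ satisfies a clause: take for
$A$ the words of $\cal K$ that fix $x$, and let every $i(w)$ be the label
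of~$x$.

\smallskip\noindent
{\em Step 2: the codes.}
Write the words of the clauses as strings in the letters $J$ and $s^{\pm1}$,
$s\in S'$. Let $\cal V$ be the set of all their prefixes, including the empty
string $\emptyset$ and the words themselves. Put
$$\Sigma=\F_2^{\cal V},\qquad P=(S'\sqcup\{0\}\sqcup{\cal T})\times\F_2.$$
For $s\in S'\cup\{0\}$ the two positions $(s,e)$ get color $s$. All positions
$(T,e)$ with $T\in\cal T$ get one further color. Fix a clause $T_0$. The code
$C$ consists of the $z\in\Sigma^P$ with
$$z(s,e)=z(0,e)=z(T_0,e),\qquad z(T,e)=0
\qquad(s\in S',\ T\ne T_0,\ e\in\F_2).$$
Write $z_w$ for the component of $z$ indexed by $w\in\cal V$. The code $D$ is
defined by the following equations, for $e\in\F_2$, $s\in S'$ and
$T\in\cal T$:
\begin{equation}\label{eq:D}
\begin{aligned}
z_{ws}(0,e)&=z_w(s,e)&&\text{if }ws\in{\cal V},\\
z_{ws^{-1}}(s,e)&=z_w(0,e)&&\text{if }ws^{-1}\in{\cal V},\\
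z_{wJ}(0,e)&=z_w(0,e+1)&&\text{if }wJ\in{\cal V},\\
z_w(T,e)&=z_\emptyset(T,e)&&\text{if }w\in T.
\end{aligned}
\end{equation}
Let $\rho=2(|{\cal V}|-1)$.

\smallskip\noindent
{\em Step 3: the dimension of $E_\pi$.}
Put $X=\F_2\times[n]$, so that
$P\times[n]=(S'\sqcup\{0\}\sqcup{\cal T})\times X$. A word $u\in C^n$ is given
by an arbitrary function $f=u(0,\cdot):X\to\Sigma$. Hence
$\dim C^n=\rho n+2n$.

Let $\pi$ be a rearrangement of length $n$. For $s\in S'\cup\{0\}$ we have
$\pi(s,x)=(s,\pi_sx)$ for a permutation $\pi_s$ of $X$. For $x\in X$ let $T(x)$
be the clause that is the first coordinate of $\pi^{-1}(T_0,x)$. With $\iota$
denoting the flip of the first coordinate of $X$, define an admissible action
by
$$\sigma(s)=\pi_s\pi_0^{-1}\quad(s\in S'),\qquad
\sigma(J)=\pi_0\iota\pi_0^{-1}.$$
For $u\circ\pi$, the first three lines of (\ref{eq:D}) read
$$f_{ws}\circ\pi_0=f_w\circ\pi_s,\qquad
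f_{ws^{-1}}\circ\pi_s=f_w\circ\pi_0,\qquad
f_{wJ}\circ\pi_0=f_w\circ\pi_0\iota.$$
Together they are equivalent to $f_w=f_\emptyset\circ\sigma(w)$ for all
$w\in\cal V$. The last line of (\ref{eq:D}) holds trivially at positions that
$\pi$ sends outside $\{T_0\}\times X$. At the others it says that
$f_\emptyset(\sigma(w)x)=f_\emptyset(x)$ for all $x\in X$ and $w\in T(x)$.
Therefore $\dim E_\pi$ is the number of components of the graph on $X$ that
joins $x$ to the points $\sigma(w)x\ne x$ with $w\in T(x)$.

If $\cal M$ does not halt, at least $2\lambda n$ points fail the test. Such a
point $x$ does not satisfy $T(x)$, so it is not isolated. The number of
components is then at most $2n-\lambda n$, and $\df(\pi)\ge(\rho+\lambda)n$.

If $\cal M$ halts, take the admissible action of Step 1 and choose for every
$x\in X$ a clause $T(x)$ that it satisfies. Let $\pi_0$ be the identity, let
$\pi_s=\sigma(s)$, and let $\pi$ exchange $(T_0,x)$ with $(T(x),x)$ for every
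$x$ while fixing the other elements of ${\cal T}\times X$. Now all points are
isolated, so $\df(\pi)=\rho n$.
\end{proof}

\section{From codes to graphs}\label{sec:graphs}

In this section we show that the relative Dilworth rate can approximate the
defect of any colored pair of codes.

\begin{thm}\label{thm:transfer}
There is an algorithm which, given a colored pair of codes and a rational
$\varepsilon>0$, produces a positive integer $d$ and undirected
vertex-transitive graphs $G_C$ and $G_D$ such that for every $n$:
\begin{enumerate}
\item[(a)] $\log M_n(G_C,G_D)\le d\cdot\df(\pi)$ for every rearrangement $\pi$
of length $n$;
\item[(b)] $\log M_n(G_C,G_D)\ge dn\,(\Delta(C,D)-\varepsilon)$.
\end{enumerate}
\end{thm}

The plan is as follows. A vertex contains many switches, each consisting of two
long strings and a bit that selects one of them. Adjacency is defined by
Hamming distances modulo several primes. Each prime turns out to act as a
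separate receiver: one must learn both strings, and another must learn the
selected string. To serve both, a scheme must nearly preserve the Hamming
distance between vectors of selecting bits, and so it must nearly permute their
coordinates. The codes $C$ and $D$ enter as linear constraints on these bits.

\subsection{The construction and an upper bound}

Put $B=b|P|$, and let $h$ be the binary entropy function. Let $c_0\ge1$ be the
absolute constant of Lemma~\ref{lem:core} below, which we may take to be an
integer. Choose a rational $\delta>0$ with
\begin{equation}\label{eq:delta}
c_0\delta\le\tfrac12,\qquad \delta+Bh(c_0\delta)<\varepsilon,
\end{equation}
and set
$$L=\lceil 3B/\delta^2\rceil,\qquad k=\lceil 30B/\delta\rceil.$$
A {\em track} is a pair $(l,t)\in[L]\times\{0,\dots,b\}$. A {\em kind} is a
triple $\kappa=(s,l,t)$ formed by a color $s$ that occurs in $P$ and a track.
Let $r$ be the number of kinds.

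For a positive integer $d$ put $m=2kd$. Distribute the $2r$ smallest primes
greater than $\sqrt m$ among the kinds, giving two primes $p_\kappa$ and
$q_\kappa$ to each kind $\kappa$. By Bertrand's postulate the largest of them,
$p^*$, is at most $4^r\sqrt m$. Hence
$$\theta:=\frac{4|P|L(b+1)\,p^*\log(m+1)}{d}$$
tends to $0$ as $d\to\infty$. We fix a $d$ for which $r\theta<\delta$. All these
choices can be made by an algorithm.

The elements of $P\times[d]$ are called {\em sites}, and the sets
$\{j\}\times[d]$ are called {\em blocks}. Sites and blocks inherit the colors
of $P$. A vertex of $G_C$ is a triple $(u,y,a)$, where
\begin{itemize}
\item $u\in C^d$;
\item $y=(y_1,\dots,y_L)$, and each {\em pad} $y_l\in\F_2^{P\times[d]}$ is
arbitrary;
\item $a$ assigns to every track and every site an arbitrary pair $(a^0,a^1)$
of $k$-bit strings.
\end{itemize}
Let $u_1,\dots,u_b\in\F_2^{P\times[d]}$ be the components of $u$, and put
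$u_0=0$. The {\em selector} of the track $(l,t)$ is the vector
$$y_l+u_t\in\F_2^{P\times[d]}.$$
Every block and every track determine two binary strings. The {\em store} is
the concatenation of the $d$ pairs $(a^0,a^1)$ at the sites of the block. The
{\em output} is the concatenation of the $d$ selected strings, where $a^e$ is
selected at a site if the selector has the value $e$ there. Stores and outputs
together are called {\em fields}. Every field has length at most $m$.

\begin{defi}\label{def:graph}
Two vertices are {\em distinguished} if there are a block and a track, of kind
$\kappa$ say, for which one of the following holds:
\begin{enumerate}
\item[(i)] the Hamming distance of the two stores is a positive multiple of
$p_\kappa$;
\item[(ii)] the two selectors agree on the block, and the Hamming distance of
the two outputs is a positive multiple of $q_\kappa$.
\end{enumerate}
Two distinct vertices are adjacent in $G_C$ if they are not distinguished. The
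graph $G_D$ is defined in the same way, with the same parameters and primes,
using $D$ instead of $C$.
\end{defi}

We say that $p_\kappa$ is the prime of a store of kind $\kappa$, and that
$q_\kappa$ is the prime of an output of that kind.

Adding a fixed vector to $a$ is an automorphism of $G_C$. So is a {\em shift}:
add a fixed element to $(u,y)$, and exchange $a^0$ with $a^1$ wherever this
changes the selector. Indeed, a shift permutes the bits of each store in a
fixed way, leaves the outputs unchanged, and preserves agreement of selectors.
It follows that $G_C$, and likewise $G_D$, is vertex-transitive.

Put $N=dn$. A vertex of $G_C^{\wedge n}$ is again a triple $(u,y,a)$, now with
$u\in C^N$ and with the set of sites $P\times[N]$. This set is divided into
blocks of size $d$, indexed by $P\times[n]$. Two vertices of the power are
distinct and non-adjacent exactly when they are distinguished in the sense of
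Definition~\ref{def:graph}.

\medskip
\begin{proof}[Proof of Theorem~\ref{thm:transfer}(a)]
Let $\hat\pi$ be the permutation of the sites that moves the blocks according
to $\pi$ and keeps the order within each block. The space $E_{\hat\pi}$ is a
direct sum of $d$ copies of $E_\pi$, so it has $2^{d\cdot\df(\pi)}$ cosets in
$C^N$. Fix a representative of each coset.

Given $(u,y,a)$, Alice sends the coset of $u$ as her note. She applies the
shift that subtracts its representative from $u$, and then composes all the
data with $\hat\pi$. The result is a vertex of $G_D^{\wedge n}$, and this is
her channel word. Two source words with the same note undergo the same shift
and the same color-preserving permutation of blocks. If they are
distinguished, then so are their images.
\end{proof}

\subsection{Each prime acts as a receiver}

For the rest of the section fix an arbitrary scheme $(\psi,c)$ of length $n$
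with $M$ messages for $(G_C,G_D)$. Since $\Delta(C,D)\le B$, in proving part
(b) we may assume that
\begin{equation}\label{eq:M}
\log M\le BN.
\end{equation}

Write $z=(u,y,a)$ and $\psi(z)=(u',y',a')$. Let $N_s$ be the number of sites of
color $s$, so $N\le N_s\le BN$. For a kind $\kappa=(s,l,t)$ let
$v_\kappa\in\F_2^{N_s}$ be the selector of the track $(l,t)$ restricted to
these sites. Let $a_\kappa$ be the $2kN_s$ bits in the stores of kind $\kappa$.
For any $v\in\F_2^{N_s}$, let $a_\kappa[v]$ be the $kN_s$ bits of $a_\kappa$
that $v$ selects. Thus $a_\kappa[v_\kappa]$ lists the outputs of kind $\kappa$.
The symbols $v'_\kappa$ and $a'_\kappa$ have the same meaning for $\psi(z)$.

Graphs defined by residues of intersection sizes go back to Frankl and Wilson
\cite{FW}. Alon \cite{Alon} played two primes against each other in zero-error
coding, and Alon and Lubetzky \cite{AL2} extended this to many primes. The next
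lemma combines their idea with the rank argument of Haemers \cite{Hae}, applied
to a source word and its image together. We write $\dist$ for Hamming distance.

\begin{lem}\label{lem:list}
Let $\kappa$ be a kind.
\begin{enumerate}
\item[(i)] Given $c(z)$ and $a'_\kappa$, there are at most $2^{\theta N}$
possible values of $a_\kappa$.
\item[(ii)] Given $c(z)$, $v_\kappa$ and $a'_\kappa[v'_\kappa]$, there are at
most $2^{\theta N}$ possible values of $a_\kappa[v_\kappa]$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $p=p_\kappa$ in case (i) and $p=q_\kappa$ in case (ii). For every possible
value choose one word $z$ that has this value and agrees with the given data.
Let $\cal Z$ be the set of chosen words. List the fields of $z$ and of
$\psi(z)$ as $\phi_1(z),\dots,\phi_\ell(z)$, where $\ell=4|P|L(b+1)n$.

We claim that for distinct $z,\tilde z\in\cal Z$ there is a $j$ such that $p$
does not divide $\dist(\phi_j(z),\phi_j(\tilde z))$. The words $z$ and
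$\tilde z$ differ in some field whose prime is $p$. If the distance there is
not divisible by $p$, we are done. Otherwise $z$ and $\tilde z$ are
distinguished; in case (ii) we use here that $v_\kappa$ is given. They have the
same note, so $\psi(z)$ and $\psi(\tilde z)$ are distinguished too. Hence in
some field, with prime $p'$ say, the distance of the images is a positive
multiple of $p'$. The images agree in all fields with prime $p$, so $p'\ne p$.
This distance is at most $m<pp'$, so it is not divisible by $p$. This proves
the claim.

By Fermat's little theorem, the ${\cal Z}\times{\cal Z}$ matrix over $\F_p$
with entries
$$\prod_{j=1}^{\ell}\Bigl(1-\dist(\phi_j(z),\phi_j(\tilde z))^{p-1}\Bigr)$$
is the identity. The Hamming distance from a fixed string is an affine function
of the bits. So for fixed $\tilde z$ the $j$-th factor is a polynomial of
degree at most $p-1$ in the at most $m$ bits of $\phi_j(z)$. The matrix of this
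factor therefore has rank at most $(m+1)^{p-1}$. Rank is submultiplicative
under entrywise products, whence
$\log|{\cal Z}|\le\ell p^*\log(m+1)=\theta N$.
\end{proof}

From now on $z$ is uniformly random, so $u,y_1,\dots,y_L,a$ are independent and
uniform. We write $\Ent$ for entropy and $\Inf$ for mutual information. Put
$$W=c(z),\qquad \Omega=(W,a,a').$$
The variable $\Omega$ reveals little more about $(u,y)$ than the note alone
could.

\begin{lem}\label{lem:info}
$\Inf(u,y;\Omega)\le\log M+\delta N$.
\end{lem}

\begin{proof}
The variable $a$ is part of $\Omega$ and is independent of $(u,y)$. Hence
$$\Inf(u,y;\Omega)=\Inf(u,y;\Omega\mid a)\le\Ent(\Omega)-\Ent(a).$$
Lemma~\ref{lem:list}(i) gives
$$\Ent(\Omega)\le\Ent(W)+\Ent(a')+\sum_\kappa\Ent(a_\kappa\mid W,a'_\kappa)
\le\log M+\Ent(a')+r\theta N.$$
Finally $\Ent(a')\le\Ent(a)$, as $a$ is uniform and $a'$ has the same length.
\end{proof}

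\subsection{Distances are preserved}

Fix a kind $\kappa=(s,l,t)$. By a {\em copy} we mean a random pair $(v,v')$
whose joint distribution with $\Omega$ is that of $(v_\kappa,v'_\kappa)$.

\begin{lem}\label{lem:dist}
Let $(v,v')$ and $(\tilde v,\tilde v')$ be two copies, coupled in any way with
each other and with the same $\Omega$. Then
$$\bigl|\E\dist(v,\tilde v)-\E\dist(v',\tilde v')\bigr|\le\delta N_s.$$
\end{lem}

\begin{proof}
Put $Y=(W,v,v',\tilde v,\tilde v')$ and $\tau=6BN$. By (\ref{eq:M}) we have
$\Ent(Y)\le BN+4N_s\le5BN$, so $\Ent(Y)+\theta N\le\tau$. Since $a_\kappa$ is
uniform, $\Ent(a_\kappa\mid Y)\ge2kN_s-\Ent(Y)$. By Lemma~\ref{lem:list}(i),
$\Ent(a'_\kappa\mid Y)\ge\Ent(a_\kappa\mid Y)-\theta N$. Thus, given $Y$, the
entropy of each of $a_\kappa$ and $a'_\kappa$ is within $\tau$ of its length.

Let $A$ be either of these two strings, and let $I$ be a set of its coordinates
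determined by $Y$. The bits outside $I$ have conditional entropy at most
$2kN_s-\E|I|$. Therefore
\begin{equation}\label{eq:sub}
\E|I|-\tau\le\Ent(A_I\mid Y)\le\E|I|.
\end{equation}

Write $o=a_\kappa[v]$ and $o'=a'_\kappa[v']$, and define $\tilde o$ and
$\tilde o'$ in the same way from the second copy. Lemma~\ref{lem:list}(ii)
gives $\Ent(o\mid o',Y)\le\theta N\le\tau$. Both $o$ and $o'$ consist of $kN_s$
bits, so (\ref{eq:sub}) yields
$$\Ent(o'\mid o,Y)=\Ent(o\mid o',Y)+\Ent(o'\mid Y)-\Ent(o\mid Y)\le2\tau.$$
The same two bounds hold for the second copy. It follows that
$$\bigl|\Ent(o,\tilde o\mid Y)-\Ent(o',\tilde o'\mid Y)\bigr|\le4\tau.$$

Given $Y$, the pair $(o,\tilde o)$ reveals one string at each site where $v$
and $\tilde v$ agree, and both strings at every other site. So it amounts to
$k(N_s+\dist(v,\tilde v))$ bits of $a_\kappa$. Likewise $(o',\tilde o')$
amounts to $k(N_s+\dist(v',\tilde v'))$ bits of $a'_\kappa$. Using
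(\ref{eq:sub}) again,
$$k\,\bigl|\E\dist(v,\tilde v)-\E\dist(v',\tilde v')\bigr|\le5\tau=30BN.$$
The choice of $k$ completes the proof.
\end{proof}

\subsection{Extracting a permutation}

We need two standard facts. The first is Marton's transportation inequality
\cite{Mar}, applied to each value of $Y$ and averaged with Jensen's inequality.

\begin{lem}[Marton]\label{lem:marton}
Let $v\in\F_2^q$ and $Y$ be random variables with finitely many values, such
that $\Ent(v\mid Y)\ge(1-\delta^2)q$. On an extension of the probability space
there is a uniform vector $x\in\F_2^q$, independent of $Y$, with
$\E\dist(v,x)\le\delta q$.
\end{lem}

For $g:\F_2^q\to\mathbb R$ let $w_j(g)=\sum_{|A|=j}\hat g(A)^2$ be its Fourier
weight at level $j$, taken with respect to the uniform measure. The second fact
is from \cite{FKN}; see \cite[Section~2.5]{OD} for this formulation. Here and
below, the constants hidden in $O(\cdot)$ are absolute.

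\begin{lem}[Friedgut, Kalai and Naor]\label{lem:fkn}
If $f:\F_2^q\to\{-1,1\}$ has $w_1(f)\ge1-\eta$, then there are $j\in[q]$ and
$\gamma\in\F_2$ such that $f(\xi)=(-1)^{\xi(j)+\gamma}$ for all but an
$O(\eta)$ fraction of the vectors $\xi$.
\end{lem}

For random vectors indexed by the sites of color $s$, we write $v\approx v'$ if
$\E\dist(v,v')=O(\delta N_s)$.

\begin{lem}\label{lem:perm}
Let $\kappa=(s,l,t)$ satisfy $\Ent(v_\kappa\mid\Omega)\ge(1-\delta^2)N_s$. Then
there are a permutation $\pi$ of the sites of color $s$ and a vector
$\gamma\in\F_2^{N_s}$, both functions of $\Omega$, such that
$$v'_\kappa\approx v_\kappa\circ\pi+\gamma.$$
\end{lem}

\begin{proof}
Write $v=v_\kappa$ and $v'=v'_\kappa$. Lemma~\ref{lem:marton} gives a uniform
$x$, independent of $\Omega$, with $\E\dist(v,x)\le\delta N_s$. Let
$Q_{\Omega,x}$ be the conditional distribution of $(v,v')$ given $(\Omega,x)$.

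Let $\tilde x$ be any vector that is generated from $(\Omega,x)$ and fresh
randomness, and is itself uniform and independent of $\Omega$. Draw
$(\tilde v,\tilde v')$ from $Q_{\Omega,\tilde x}$, again with fresh randomness.
Then $(\Omega,\tilde x,\tilde v,\tilde v')$ has the same distribution as
$(\Omega,x,v,v')$. Lemma~\ref{lem:dist} and the triangle inequality give
\begin{equation}\label{eq:iso}
\bigl|\E\dist(v',\tilde v')-\E\dist(x,\tilde x)\bigr|\le3\delta N_s.
\end{equation}

For each site $i$ of color $s$ and each value of $\Omega$ define a function
with values in $[-1,1]$ by
$$g_{i,\Omega}(\xi)=\mathbb E\bigl[(-1)^{v'(i)}\,\big|\,\Omega,\ x=\xi\bigr].$$
Let $\bar w_j$ be the mean of $w_j(g_{i,\Omega})$ over $\Omega$ and a uniform
site $i$. Note that $\sum_j\bar w_j\le1$. For $\nu\in[0,1]$, obtain $\tilde x$
from $x$ by flipping each bit independently with probability $(1-\nu)/2$. Since
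$v'$ and $\tilde v'$ are independent given $(\Omega,x,\tilde x)$,
$$\E\dist(v',\tilde v')
=\sum_i\frac{1-\E g_{i,\Omega}(x)g_{i,\Omega}(\tilde x)}2
=\frac{N_s}2\Bigl(1-\sum_j\nu^j\bar w_j\Bigr).$$
By (\ref{eq:iso}), $|\sum_j\nu^j\bar w_j-\nu|\le6\delta$. Taking $\nu=0$ gives
$\bar w_0\le6\delta$. Taking $\nu=1/2$ then gives
$$\tfrac12-6\delta\le6\delta+\tfrac12\bar w_1+\tfrac14(1-\bar w_1),$$
that is, $1-\bar w_1\le48\delta$.

Fix $i$ and a value of $\Omega$. Put $g=g_{i,\Omega}$ and $\eta=1-w_1(g)$, and
let $f$ be the sign of $g$, with $f=1$ where $g=0$. We have
$$\|f-g\|_2^2\le\E(1-|g|)\le1-\E g^2\le\eta.$$
The squared distance of $g$ from its level one part is also at most $\eta$.
Hence $f$ is within squared distance $4\eta$ of a function of level one, and
$w_1(f)\ge1-4\eta$. Moreover, $(-1)^{v'(i)}$ differs from $f(x)$ with
conditional probability $\frac12\E(1-|g|)\le\eta/2$. By Lemma~\ref{lem:fkn}
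there are a site $\varphi(i)$ and a bit $\gamma(i)$ such that
$v'(i)\ne x(\varphi(i))+\gamma(i)$ has conditional probability $O(\eta)$.
Averaging over $i$ and $\Omega$, we obtain a map $\varphi$ and a vector
$\gamma$, both functions of $\Omega$, with
\begin{equation}\label{eq:dict}
v'\approx x\circ\varphi+\gamma.
\end{equation}

It remains to make $\varphi$ bijective. Now obtain $\tilde x$ from $x$ by
flipping all the bits outside the image of $\varphi$. This vector is uniform
for every value of $\Omega$, and $\tilde x\circ\varphi=x\circ\varphi$. Applying
(\ref{eq:dict}) to both copies gives $v'\approx\tilde v'$, so
$x\approx\tilde x$ by (\ref{eq:iso}). In other words, the image of $\varphi$
misses $O(\delta N_s)$ sites in expectation. A map of a finite set to itself
that misses $q$ elements can be made a permutation by changing $q$ of its
values. In this way we get a permutation $\pi$, determined by $\Omega$, with
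$v'\approx x\circ\pi+\gamma$. Finally $x\circ\pi\approx v\circ\pi$, because
$\pi$ is a permutation.
\end{proof}

\subsection{The lower bound}

Given $\Omega$, the word $u$ may be far from uniform, so Lemma~\ref{lem:perm}
would not apply to it directly. The pads remove this difficulty. They also
force all components of $u$ to be moved by the same permutation.

\begin{lem}\label{lem:core}
There are a rearrangement $\pi$ of length $N$ and a vector
$\gamma\in\Sigma^{P\times[N]}$, both functions of $\Omega$, such that the
$BN$-bit vector
$$e=u'+u\circ\pi+\gamma$$
has expected Hamming weight at most $c_0\delta BN$, where $c_0$ is an absolute
constant.
\end{lem}

\begin{proof}
Put $Y=(\Omega,u,u')$. The pads are independent of each other and of $u$. By
Lemma~\ref{lem:info} and (\ref{eq:M}),
$$\sum_{l=1}^L\Inf(y_l;Y)\le\Inf(y;Y)\le\Inf(u,y;\Omega)+\Ent(u')\le3BN.$$
By the choice of $L$ we can fix an $l$ with $\Inf(y_l;Y)\le\delta^2N$.

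Fix a color $s$, and restrict all vectors to the sites of that color. Then
\begin{equation}\label{eq:pad}
\Ent(y_l\mid Y)\ge(1-\delta^2)N_s.
\end{equation}
For $0\le t\le b$ we have
$\Ent(y_l+u_t\mid\Omega)\ge\Ent(y_l+u_t\mid Y)=\Ent(y_l\mid Y)$. So
Lemma~\ref{lem:perm} applies to each kind $(s,l,t)$. It gives permutations
$\pi_t$ and vectors $\gamma_t$, determined by $\Omega$, with
$$y'_l+u'_t\approx(y_l+u_t)\circ\pi_t+\gamma_t.$$
By (\ref{eq:pad}) and Lemma~\ref{lem:marton} there is a uniform vector
$x\approx y_l$ that is independent of $Y$. For $t\ge1$, add the relations for
$t$ and for $0$, and replace $y_l$ by $x$. As $u_0=u'_0=0$, we get
\begin{equation}\label{eq:tie}
u'_t\approx u_t\circ\pi_t+\gamma_t+\gamma_0+x\circ\pi_t+x\circ\pi_0.
\end{equation}
Everything in (\ref{eq:tie}) except $x$ is determined by $Y$. Given $Y$, at a
site $i$ with $\pi_t(i)\ne\pi_0(i)$ the two sides therefore differ with
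probability exactly $1/2$. So the expected number of such sites is
$O(\delta N_s)$. At all other sites the last two terms cancel, and hence
$$u'_t\approx u_t\circ\pi_0+\gamma_t+\gamma_0.$$

The permutations $\pi_0$ obtained for the various colors together form a
rearrangement $\pi$, and the vectors $\gamma_t+\gamma_0$ form $\gamma$. Summing
the errors over $t\in[b]$ and over the colors gives
$O(\delta b\sum_sN_s)=O(\delta BN)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}(b)]
Take $\pi$, $\gamma$ and $e$ from Lemma~\ref{lem:core}. Entropy is subadditive,
and $h$ is concave and increasing on $[0,1/2]$. Thus
$\Ent(e)\le BNh(c_0\delta)$.

Fix the values of $\Omega$ and $e$. This fixes $\pi$ and $\gamma$. If two pairs
$(u,u')$ and $(\tilde u,\tilde u')$ are consistent with these values, then
$$(u+\tilde u)\circ\pi=u'+\tilde u'\in D^N.$$
So all possible values of $u$ lie in one coset of $E_\pi$. By the definition of
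the defect, $E_\pi$ has codimension at least $\Delta(C,D)N$ in $C^N$. Since $u$
is uniform on $C^N$, Lemma~\ref{lem:info} gives
$$\Delta(C,D)N\le\Inf(u;\Omega,e)\le\Inf(u;\Omega)+\Ent(e)
\le\log M+\delta N+BNh(c_0\delta).$$
By (\ref{eq:delta}), $\log M\ge(\Delta(C,D)-\varepsilon)N$.
\end{proof}

\section{Uncomputability and its consequences}\label{sec:cons}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:codes} to $\cal M$, and then
Theorem~\ref{thm:transfer} with $\varepsilon=\lambda/2$. Put
$j=\lceil2/\lambda\rceil$ and
$$G=G_C^{\wedge j},\qquad H=(G_D\wedge\Kb_{2^{d\rho}})^{\wedge j}.$$
Both graphs are vertex-transitive.

If $\cal M$ halts, then $M_n(G_C,G_D)\le2^{d\rho n}$ for some $n$. This means
that $G_C^{\wedge n}\le(G_D\wedge\Kb_{2^{d\rho}})^{\wedge n}$, and so
$G^{\wedge n}\le H^{\wedge n}$.

If $\cal M$ does not halt, then $R(G_C,G_D)\ge d(\rho+\lambda/2)$. Now
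(\ref{eq:scale}) gives $R(G,H)\ge jd\lambda/2\ge1$.
\end{proof}

\begin{cor}\label{cor:approx}
Let $A>0$ be any constant. None of the following parameters of two undirected
graphs can be computed by an algorithm with additive error at most $A$:
\begin{enumerate}
\item[(i)] the relative Dilworth rate;
\item[(ii)] the information ratio;
\item[(iii)] the asymptotic spectrum distance.
\end{enumerate}
\end{cor}

\begin{proof}
Let $G$ and $H$ be the graphs of Theorem~\ref{thm:main}. In each case we
produce a gap between halting and non-halting machines that exceeds $2A$ for a
computable choice of $j$. An approximation algorithm would then solve the
halting problem.

(i) The rate $R(G^{\wedge j},H^{\wedge j})$ is $0$ if $\cal M$ halts, and at
least $j$ otherwise.

(ii) Put $\mu=\lceil\log|V(H)|\rceil$. Suppose that $\cal M$ does not halt and
that $G^{\wedge k}\le H^{\wedge n}$. Then $n>k$, since otherwise $R(G,H)=0$.
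Sending the last $n-k$ channel letters in the note gives a scheme of length $k$
with at most $2^{\mu(n-k)}$ messages. Hence $\mu(n-k)\ge k$, that is,
$k/n\le\mu/(\mu+1)$. Consequently $\Ir(H^{\wedge j}/G)\le j-j/(\mu+1)$. If
$\cal M$ halts, then $\Ir(H^{\wedge j}/G)\ge j$.

(iii) Let $q=|V(H)|^j$, and let $G'$ be the disjoint union of $G^{\wedge j}$
and $\Kb_q$. Every spectral point satisfies $F(G')\ge q\ge F(H^{\wedge j})$. So
the distance of $G'$ and $H^{\wedge j}$ is
$$q+\sup_F\bigl(F(G)^j-F(H)^j\bigr).$$
This is at most $q$ if $\cal M$ halts. Otherwise $\sup_FF(G)/F(H)\ge2$ by
Proposition~\ref{prop:dual}. As $F(H)\ge1$, the distance is then at least
$q+2^j-1$.
\end{proof}

One might hope to understand the asymptotic spectrum by finding more and more
explicit bounds like the Lov\'asz number. Such a list is never complete, even
if it is infinite.

\begin{cor}\label{cor:list}
Let $F_1,F_2,\dots$ be positive graph parameters that are monotone under $\le$
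and multiplicative under the AND product. Suppose that an algorithm computes
$F_i(G)$ from $i$ and $G$ to any given precision. Then there are
vertex-transitive graphs $G$ and $H$ such that $F_i(G)\le F_i(H)$ for every
$i$, although $\sup_FF(G)/F(H)\ge2$ over the spectral points $F$.
\end{cor}

\begin{proof}
For a machine $\cal M$ take the graphs of Theorem~\ref{thm:main}. The set of
machines for which $F_i(G)>F_i(H)$ holds for some $i$ is recursively
enumerable. It contains no halting machine, because
$G^{\wedge n}\le H^{\wedge n}$ implies $F_i(G)\le F_i(H)$. The set of
non-halting machines is not recursively enumerable, so one of them is missed.
Its graphs have the required properties by Proposition~\ref{prop:dual}.
\end{proof}

\begin{rem}
{\rm Each number $M_n(G,H)$ can be found by exhaustive search. So the block
length needed to come within $1/3$ of $R(G,H)$ is not bounded by any computable
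function of $|V(G)|$ and $|V(H)|$. For the same reason $R(G,H)$ can be
approximated with an oracle for the halting problem. Approximating the rate is
therefore exactly as hard as the halting problem.} $\Diamond$
\end{rem}

\section{Open problems}\label{sec:open}

The receivers of Lemma~\ref{lem:list} want different parts of the source word,
and this is what forces a scheme to permute coordinates. If $G$ is edgeless,
they all want the whole word and our argument gives nothing. The basic question
about a single graph is thus left open here.

\begin{prob}
Is there an algorithm that approximates the Dilworth rate of a digraph, or the
Shannon capacity of a graph, to any given precision?
\end{prob}

The gap in Corollary~\ref{cor:approx}(ii) is large in absolute terms, but small
compared with the information ratio itself.

\begin{prob}
Can the information ratio be approximated to within a constant factor?
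\end{prob}

Theorem~\ref{thm:main} excludes one algorithm that works for all pairs of
graphs. It still allows each pair to have an algorithm of its own.

\begin{prob}
Are there two graphs $G$ and $H$ for which $R(G,H)$ is not a computable real
number?
\end{prob}

\end{document}
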